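\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\g}{\mf{g}}
\newcommand{\cg}{\check{\mf{g}}}
\newcommand{\affg}{\widehat{\mf{g}}}
\newcommand{\fa}{\mf{a}}
\newcommand{\fb}{\mf{b}}
\newcommand{\fk}{\mf{k}}
\newcommand{\fm}{\mf{m}}
\newcommand{\fz}{\mf{z}}
\newcommand{\LZ}{\mc{Z}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\Weyl}{\mathbb{V}}
\newcommand{\Irr}{\mathbb{L}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lam}{\lambda}
\newcommand{\semiinf}{\frac{\infty}{2}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sch}{sch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}

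\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}

\title{Twisted chiral algebras of class $\mathcal{S}$ and S-duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the chiral algebras of class $\mc{S}$ for punctured surfaces of
any genus with arbitrary outer automorphism twists, including the twist of type
$A_{2n}$ and the cyclic and non-abelian triality twists of type $D_4$. We prove
that they satisfy the gluing law along every system of circles, in all
cohomological degrees. Thus different pants decompositions, which may involve
different gauge groups, give isomorphic vertex algebras, as predicted by
S-duality. The main tool is a description of gluing along an affine Lie algebra
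in terms of its Feigin-Frenkel center.
\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be a simply laced simple Lie algebra over $\C$, $\cg$ its Langlands
dual, and $\Gamma$ the group of diagram automorphisms. A {\em twisted surface}
$\Sigma$ is a compact oriented surface with finitely many punctures, together
with a principal $\Gamma$-bundle on their complement. To a puncture with
monodromy $\sigma$ one attaches the Langlands dual $\g_\sigma$ of the fixed
point algebra $\cg^\sigma$. So $\g_1=\g$, and for $\sigma\ne 1$ the list is
\[
\begin{array}{c|ccccc}
\g & A_{2n-1} & A_{2n} & D_{n+1} & E_6 & D_4\ (\sigma^3=1)\\ \hline
\cg^\sigma & C_n & B_n & B_n & F_4 & G_2\\
\g_\sigma & B_n & C_n & C_n & F_4 & G_2
\end{array}
\]

We attach to every twisted surface a vertex superalgebra $\V_\Sigma$ with
commuting critical level actions of the affine Lie algebras
$\affg_{\sigma_j}$, one for each puncture. The sphere with monodromies
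$\sigma,\sigma^{-1}$ gives the chiral differential operators on the simply
connected group $G_\sigma$, and Drinfeld-Sokolov reduction erases an untwisted
puncture (Proposition \ref{Pro:initial}). Our main result (Theorem
\ref{Th:main}) is the gluing law
\begin{align}\label{eq:gluing}
H^{\semiinf+\bullet}(\affg_\sigma,\g_\sigma,\V_\Sigma)\cong \V_{\Sigma'}.
\end{align}
Here $\Sigma'$ is obtained by joining two punctures of $\Sigma$ with
monodromies $\sigma^{\pm1}$, which may lie on the same component, and
\eqref{eq:gluing} is an isomorphism of vertex algebras.

Suppose that $\Sigma$ is connected of genus $g$, with $b\geq 1$ punctures and
$2g-2+b>0$. Then $\V_\Sigma$ is conical and conformal of central charge
\begin{align}\label{eq:cc}
\sum_{j=1}^b\dim\g_{\sigma_j}-(2g-2+b)\bigl(\rk\g+24(\rho|\rho^\vee)\bigr),
\end{align}
and its supercharacter is
\begin{align}\label{eq:index}
\sch\V_\Sigma=\sum_{\lam\in P_+^H}
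\left(\frac{q^{\langle\lam,\rho^\vee\rangle}\prod_{n\geq1}(1-q^n)^{\rk\g}}
{\prod_{\alpha\in\Delta_+}(1-q^{\langle\lam+\rho,\alpha^\vee\rangle})}
\right)^{2g-2+b}\ \prod_{j=1}^b\ch\Weyl^{(j)}_\lam
\end{align}
(Proposition \ref{Pro:character}). In this formula $H\subset\Gamma$ is the
monodromy group, $P_+^H$ is the set of $H$-invariant dominant integral weights
of $\g$, and $\Weyl_\lam^{(j)}$ is the Weyl module of $\affg_{\sigma_j}$.

The problem comes from physics. A twisted surface defines a four-dimensional
theory of class $\mc{S}$ \cite{Gai,Tac,CDT}, and hence a vertex algebra
\cite{BLL,BPRR}. Each pants decomposition presents this vertex algebra as the
semi-infinite cohomology of a tensor product of {\em trinion} algebras, those
of the three-punctured spheres. S-duality predicts that the answer does not
depend on the decomposition. Formula \eqref{eq:index} is the expected Schur
index, cf.\ \cite{LPR}.

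The untwisted algebras of genus zero were constructed by Arakawa \cite{Ara}.
His idea is that at the critical level Drinfeld-Sokolov reduction can be
undone, by gluing on the equivariant $W$-algebra along the Feigin-Frenkel
center. The work closest to ours is that of Beem and Nair \cite{BN}. They
combined this idea with the fact that the center for $\g_\sigma$ is a quotient
of the center for $\g$. In this way they defined trinions with monodromies
$(1,\sigma,\sigma^{-1})$, and they studied the genus zero algebras built from
these, together with the duality moves on four-punctured spheres.

To our knowledge two questions remained open. The first is to construct the
trinions with three twisted punctures, which occur in type $D_4$ (see
\cite{DES} for the physics). The second is to prove independence of the pants
decomposition in general. Consider for instance the once-punctured torus with
holonomies $1$ and $\sigma$. Cutting along one cycle or the other leads to the
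prediction
\begin{align}\label{eq:ab}
H^{\semiinf+\bullet}(\affg,\g,\V_{(1,1,1)})\cong
H^{\semiinf+\bullet}(\affg_\sigma,\g_\sigma,\V_{(1,\sigma,\sigma^{-1})}),
\end{align}
where the diagonal action on the left is twisted by $\sigma$. This is the
chiral form of the duality of Tachikawa \cite{Tac}. It compares, for example,
an $E_6$-cohomology with an $F_4$-cohomology, and both are nonzero in
infinitely many degrees. Theorem \ref{Th:main} answers both questions. Type
$A_{2n}$, whose physics is studied in \cite{BP}, needs no separate treatment.

We extend Arakawa's idea in two directions. First, his inverse functor can be
applied to {\em any} vertex algebra supported on monodromy-free opers (Theorem
\ref{Th:inverse}); we deduce this from Rybnikov's theorem on the Gaudin model
\cite{Ryb}. Second, gluing along $\affg$ is a subalgebra of gluing along the
center, namely the kernel of $\dim\g$ explicit odd operators (Theorem
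\ref{Th:comparison}). These two statements may be viewed as vertex algebra
counterparts of the critical level fundamental local equivalence of \cite{GLC}
and of its compatibility with duality, though we do not use that paper. They
turn \eqref{eq:gluing} into an excess intersection computation for linear
spaces of opers. The excess is carried by free fermions, in analogy with the
obstruction bundle of Chen and Ruan \cite{CR}.

We do not determine the associated varieties of the $\V_\Sigma$, and we do not
assemble our isomorphisms into an action of the mapping class group.

The sections are arranged as follows. Section \ref{sec:opers} sets up the
equations for monodromy-free opers. Section \ref{sec:DS} treats the inverse of
Drinfeld-Sokolov reduction, and Section \ref{sec:comparison} compares the two
kinds of gluing. In Section \ref{sec:centralizer} we adjoin fermions to the
chiral universal centralizer and compute how the resulting algebras glue. The
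algebras $\V_\Sigma$ are defined and studied in Section \ref{sec:classS}.
Appendix \ref{sec:examples} contains examples.

\section{Monodromy-free opers and the Feigin-Frenkel center}\label{sec:opers}

Vertex algebras are allowed to be superalgebras, and are graded by a weight in
$\frac12\Z$. A graded space is {\em of finite type} if its weights are bounded
below and its weight spaces are finite-dimensional. We write $N^\vee$ for the
restricted dual of $N$.

The letters $\fa,\fb,\fk$ denote semisimple Lie algebras with a fixed principal
triple $(e,h,f)$, normalized by $[h,e]=e$, $[h,f]=-f$. Homomorphisms are
required to preserve the triples. They integrate to the adjoint groups, since a
principal triple has trivial centralizer in the adjoint group. An
{\em $\fa$-module} is a finite-dimensional representation $E$ of the adjoint
group. We choose a basis $p_i$ of $E^e$ with $hp_i=d_ip_i$, and call the pairs
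$a=(i,n)$, $n\in\Z$, the {\em modes} of $E$.

Let $\fz_\fa$ be the Feigin-Frenkel center attached to the Langlands dual of
$\fa$. By \cite{FF,Fre} it is canonically the algebra of functions on
$\fa$-opers on the disc. Its generating fields
$P_i(t)=\sum_nP_{i,n}t^{-n-d_i-1}$ are the coefficients of the oper
\[
\partial_t+f+\sum_iP_i(t)p_i\qquad(p_i\in\fa^e).
\]
Put $\LZ=\C[P_{i,n}]$; the operator $P_{i,n}$ lowers weights by $n$. A
homomorphism $\fa\to\fk$ induces a linear map $\fa^e\to\fk^e$, and so a
homomorphism $\fz_\fk\to\fz_\fa$.

Conjugation by $t^h$ turns the oper into
$\partial_t+t^{-1}(f-h+\sum P_{i,n}t^{-n}p_i)$. If $P_{i,n}=0$ for $n\neq0$,
this is $\partial_t+r/t$ with $r$ regular. Its monodromy is trivial exactly
when $r$ is conjugate to $-\lam-h$ for a dominant coweight $\lam$ of the
adjoint group. We then denote $r$ by $r_\lam$ and the corresponding character
of $\LZ$ by $\chi_\lam$.

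Fix $\lam$ and put $y_a=P_a-\chi_\lam(P_a)$. Let $R$ be the span of the
homogeneous formal power series in the $y_a$. It acts on every graded
$\LZ$-module of finite type on which the $y_{i,0}$ are locally nilpotent,
because only finitely many monomials of a given weight are nonzero on a given
vector. The same remark applies to series in several sets of variables, even or
odd.

A further conjugation by $t^{r_\lam}$ gives
$\nabla=\partial_t+t^{-1}\sum y_{i,n}t^{-n}t^{\ad r_\lam}p_i$. By induction on
the order in $y$, there are unique $\xi\in\fa[t^{\pm1}][[y]]$ and
$\mu\in\fa[[y]]$, vanishing at $y=0$, such that $\xi$ has no $t^0$-term and
\[
e^{\xi}\,\nabla\,e^{-\xi}=\partial_t+\mu(y)/t .
\]
Over a local Artinian ring, a deformation of $\chi_\lam$ is monodromy-free if
and only if $\mu=0$. Apply the same procedure to $\fa\ltimes E$, with further
variables $w_a$ indexed by the modes of $E$. The $E$-component of the result is
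linear in $w$, and we write it as
\[
\nu_E(y;w)=\sum_a\nu_a(y)w_a .
\]
Uniqueness has the following consequences. The components of $\mu$ and $\nu_E$
in the $n$-eigenspace of $r_\lam$ are homogeneous and lower weights by $n$. The
series $\nu_E$ is additive in $E$ and compatible with restriction along
homomorphisms $\varphi:\fa\to\fk$. Finally,
\begin{align}\label{eq:functorial}
\mu_\fk(\varphi y)=\varphi\mu_\fa(y),\qquad
\nu_\fa(y;w)=\sum_a\frac{\partial\mu}{\partial y_a}w_a .
\end{align}

The constant term $\nu_{(i,n)}(0)$ is the projection of $p_i$ to the
$n$-eigenspace $E_n$ of $r_\lam$. These projections span $E_n$. Indeed
$E=E^e\oplus fE$, and $r_\lam-n-f$ does not lower the $h$-degree, so
$E=E^e+(r_\lam-n)E$ by descending induction. Choose a set $S$ of modes such
that the $\nu_a(0)$, $a\in S$, form a basis of $E$. Let $J=J_E$ be its
complement, and $J_\pm$ the set of $(i,n)\in J$ with $\pm n>0$.

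Call $E$ {\em admissible} if it is self-dual and $\dim E_0=\dim E^e$ for all
$\lam$. Given $\fa\to\fk$, each self-dual summand of $\fk$ is admissible: the
inequality $\dim E_0\leq\dim E^e$ holds for all summands, and it is an equality
for $\fk$ because $r_\lam$ is regular. For admissible $E$ we have
$J=J_+\sqcup J_-$, and $S$ contains exactly $\sum_id_i$ modes with $n<0$. Let
$|E|_\lam$ be the sum of the positive eigenvalues of $r_\lam$ on $E$, and put
\begin{align}\label{eq:zeta}
\zeta_\lam(E)=q^{(|E|_0-|E|_\lam)/2}\prod_{(i,n)\in J_+}(1-q^n)^{-1}.
\end{align}
This series is multiplicative in $E$ and unchanged by restriction. The bracket
in \eqref{eq:index} is $\zeta_\lam(\cg)^{-1}$.

Let $\Lambda(E)$ be the $bc$-system with generators $b_i,c^i$ of weights
$d_i+1,-d_i$ and degrees $-1,1$. We denote the modes of the $b_i$ by $b_a$, and
the dual modes by $c^a$. If $\theta$ is a vector-valued operator on $C$, then
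$C^\theta$ is the joint kernel of its components.

\begin{Lem}\label{Lem:Clifford}
Let $(N,Q_N)$ be a complex of $R$-modules of finite type, where $R$ may involve
several sets of variables. Equip $C=N\otimes\Lambda(E)$ with a weight
preserving differential $Q=Q_N+\sum u_ac^a$, $u_a\in R$. Let
$\theta=\sum\theta_ab_a$, where $\theta_a\in E\otimes R$ has the same constant
term and homogeneity as $\nu_a$, and assume $[Q,\theta]=0$.
\begin{enumerate}
\item As complexes $C\cong C^\theta\otimes\bigwedge(\C^{\dim E})$, with
exterior generators in degree one, and $H(C^\theta)=H(C)^\theta$.
\item If $E$ is admissible, then $C^\theta$ is isomorphic to
\[
K_J(N)=N\otimes\bigwedge(b_a:a\in J_-)\otimes\bigwedge(c^a:a\in J_+)
\]
with differential $Q_N+\sum_{a\in J}u_ac^a$. The unit of the exterior algebra
has degree $0$ and weight $|E|_\lam-|E|_0$.
\end{enumerate}
\end{Lem}

\begin{proof}
The square matrix $(\theta_a)_{a\in S}$ is invertible over $R$. So there are
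$R$-linear combinations of the $c^a$, $a\in S$, dual to the components of
$\theta$. They anticommute with $Q$, and together with $\theta$ they generate a
Clifford algebra on $2\dim E$ generators. This gives (1), and also
$C^\theta\cong C/\sum_{a\in S}c^aC$.

Let $\Omega\in\Lambda(E)$ be the vector killed by $b_{(i,n)}$ for $n\geq0$ and
by $c^{(i,n)}$ for $n<0$. The quotient of $\Lambda(E)$ by the $c^a$, $a\in S$,
is freely generated over the exterior algebra in (2) by
$\prod_{(i,n)\in S,\,n<0}b_{(i,n)}\Omega$. The vacuum is
$\prod_i\prod_{n=1}^{d_i}b_{(i,-n)}\Omega$. Comparing the two vectors gives the
degree and the weight.
\end{proof}

\begin{Def}
Let $\mc{A}_\fa$ be the category of graded $\LZ$-modules
$N=\bigoplus_\lam N_{[\lam]}$ such that each {\em block} $N_{[\lam]}$ is of
finite type, the $y_{i,0}$ are locally nilpotent on it, and $\mu$ acts on it by
zero. An {\em algebra in $\mc{A}_\fa$} is a vertex algebra with a homomorphism
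from $\fz_\fa$ that makes it an object of $\mc{A}_\fa$.
\end{Def}

By \eqref{eq:functorial}, an injection $\fa\to\fk$ turns objects of
$\mc{A}_\fa$ into objects of $\mc{A}_\fk$.

Let $N\in\mc{A}_{\fa\oplus\fa}$, and denote the two sets of operators by $P_a$
and $P'_a$. Following \cite[\S9]{Ara}, consider the complex
\[
C(N)=N\otimes\Lambda(\fa),\qquad Q=\sum_a(P_a-P'_a)c^a,
\]
and denote its cohomology by $H^\bullet(\LZ,N)$. If $N$ is an algebra, $C(N)$
is a differential graded vertex algebra. The block $(\lam,\lam')$ is acyclic
for $\lam\neq\lam'$, since some $[Q,b_{(i,0)}]$ is invertible there. On the
block $(\lam,\lam)$ choose homogeneous series $m_a$ and define an $\fa$-valued
operator $\eta$ by
\begin{align}\label{eq:eta}
\mu(y)-\mu(y')=\sum_am_a(y,y')(y_a-y_a'),\qquad \eta=\sum_am_a(y,y')\,b_a .
\end{align}
Then $m_a(y,y)=\partial\mu/\partial y_a$ and $[Q,\eta]=\mu(y)-\mu(y')=0$, so
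Lemma \ref{Lem:Clifford} applies. We write $C(N)^\eta$ and
$H^\bullet(\LZ,N)^\eta$ for the sums of the kernels over the diagonal blocks.

\section{Inverting the Drinfeld-Sokolov reduction}\label{sec:DS}

In this section and the next, $\g$ denotes the Langlands dual of an arbitrary
$\fa$, and $G$ its simply connected group. Let $\KL_\fa$ be the category of
graded $G[[t]]$-integrable $\affg$-modules of critical level whose blocks, the
generalized eigenspaces of the $P_{i,0}$, are of finite type. It contains the
Weyl module $\Weyl_\lam$ induced from the simple $\g$-module $V_\lam$, and its
simple graded quotient $\Irr_\lam$. Algebras in $\KL_\fa$ are defined as above,
with the critical affine vertex algebra in place of $\fz_\fa$. Let $\Psi$ be
the principal Drinfeld-Sokolov reduction.

Let $\tau$ be the diagram automorphism $-w_0$ of $\g$. If $M$ has two commuting
critical level actions $\iota_1,\iota_2$, we put
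\[
\Tr(M)=H^{\semiinf+\bullet}(\affg,\g,M),\qquad
\text{with $\affg$ acting by }\iota_1+\iota_2\tau,
\]
and $M\circ M'=\Tr(M\otimes M')$. Let $\D$ be the algebra of chiral
differential operators on $G$ at the critical level, with its right action
twisted by $\tau$. The two actions then agree on $\fz_\fa$ \cite{FG04}. This
normalization removes the involution from the formulas of \cite{Ara}. The
reduction $\W$ of $\D$ for the left action is the equivariant $W$-algebra, and
$\I=\I_\fa=\Psi(\W)$ is the chiral universal centralizer. Set
\[
\Phi(N)=\Phi_\fa(N)=H^0(\LZ,\W\otimes N)\qquad(N\in\mc{A}_\fa).
\]
We shall use the following known results.

\begin{Th}\label{Th:known}
\begin{enumerate}
\item {\rm(\cite{FG09})} The functor $\Psi$ is exact, and is a $\LZ$-linear
equivalence $\KL_\fa\to\mc{A}_\fa$.
\item {\rm(\cite{FG10}, \cite[\S8]{Ara})} The module
$\fz_\lam=\Psi(\Weyl_\lam)$ is the algebra of functions on monodromy-free opers
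with regular singularity and the residue of $\chi_\lam$. Its character is
$\zeta_\lam(\fa)$. We have $\Irr_\lam=\Weyl_\lam/\sum y_a\Weyl_\lam$, and
$\C_\lam=\Psi(\Irr_\lam)$ is one-dimensional. For $M$ in the block $\lam$,
\[
\ch M=\ch\Psi(M)\cdot\ch\Weyl_\lam\big/\zeta_\lam(\fa).
\]
\item {\rm(\cite{AG}, \cite[Theorem 6.8]{Ara})} For $M\in\KL_\fa$ we have
$\D\circ M\cong M$ and $\W\circ M\cong\Psi(M)$, concentrated in degree zero.
\item {\rm(\cite[Theorems 9.9, 9.11]{Ara})} For $M\in\KL_\fa$ we have
$\Phi\Psi(M)\cong M$. In particular $\Phi(\W)\cong\D$.
\item {\rm(\cite[\S\S6--7]{Ara})} The block $\W_{[\lam]}$ has a filtration by
shifts of $\Weyl_\lam$, and character $\zeta_\lam(\fa)\ch\Weyl_\lam$. The
vertex algebra $\I$ is simple, being a strict chiral quantization of a smooth
symplectic variety.
\end{enumerate}
The isomorphisms in {\rm(3)} and {\rm(4)} are natural in $M$, and are
isomorphisms of vertex algebras when $M$ is an algebra.
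\end{Th}

In \cite{FG09} the target of $\Psi$ consists of the modules supported on the
closed ind-subscheme of unramified opers, and (1) is the graded version of that
theorem. For graded modules of finite type the support condition can be tested
on finite-dimensional graded quotients of cyclic submodules, where it reads
$\mu=0$.

\begin{Rem}
The proof of (4) requires identifying the weight zero part
$U=\bigoplus V_\lam\otimes V_\lam$ of $\Phi(\W)$ with $\mc{O}(G)$ as an
algebra. We could not follow the use of \cite[Lemma 9.10]{Ara} at this point,
so we record another argument. Evaluate both factors $\W$ at the same point of
the associated variety, and set the ghosts to zero. This kills coboundaries and
defines a character $\epsilon$ of $U$. By \cite[Propositions 6.5, 9.3,
9.6]{Ara}, the ghost-free part of the summand $\lam$ is
$V_\lam\otimes V_\lam$ times the canonical element of a perfect
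$\fz_\fa$-bilinear pairing on $\fz_\lam$. So $\epsilon$ is a nondegenerate
pairing on each summand, and the $G$-equivariant algebra map $U\to\mc{O}(G)$
defined by $\epsilon$ is bijective.
\end{Rem}

We use $\Psi$ only through Theorem \ref{Th:known}. All other complexes below
become finite-dimensional once we fix the total weight and the block of each
tensor factor, so their spectral sequences converge.

\begin{Lem}\label{Lem:free}
Fix $\lam$ and $J=J_\fa$.
\begin{enumerate}
\item We have $\fz_\lam\cong\C[y_a:a\in J_-]$. A cyclic object of the block
$\lam$ that is killed by all $y_{i,n}$, $n\geq0$, is a quotient of $\fz_\lam$.
\item Let $N$ be $\W_{[\lam]}$ or $\I_{[\lam]}$. For any $J'\subset J$, the
complex $K_{J'}(N)$ with differential $\sum_{a\in J'}y_ac^a$ has cohomology
only in degree zero.
\item For $N\in\mc{A}_\fa$, the complexes $C(\W\otimes N)^\eta$ and
$C(\I\otimes N)^\eta$ have cohomology only in degree zero.
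\end{enumerate}
\end{Lem}

\begin{proof}
(1) Modulo the $y_{i,n}$ with $n\geq0$, the equations $\mu=0$ express the
$y_a$, $a\in S$, as polynomials in the $y_a$, $a\in J_-$, by induction on the
weight. So the universal module of this kind is a quotient of
$\C[y_a:a\in J_-]$. It surjects onto $\fz_\lam$, which has the character of
this polynomial ring up to a shift.

(2) By (1) and Theorem \ref{Th:known}(2), the module $\Weyl_\lam$ is generated
over $\C[y_a:a\in J_-]$ by a lift of $\Irr_\lam$, and by its character it is
free. Hence $\W_{[\lam]}$ is free. Put
$\overline{\W}=\W_{[\lam]}/\sum_{a\in J_-}y_a\W_{[\lam]}$. Then
$K_J(\W_{[\lam]})$ computes the Koszul cohomology of $\overline{\W}$ for the
$y_a$, $a\in J_+$. By Lemma \ref{Lem:Clifford}, the joint kernel of these
operators is $\Phi(\C_\lam)\cong\Irr_\lam$, up to a shift. They lower weights,
so $\overline{\W}$ embeds into the cofree module
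$\Irr_\lam\otimes\C[y_a:a\in J_+]^\vee$, with matching lowest weights. By
Theorem \ref{Th:known}(5) the two characters agree. Thus $\overline{\W}$ is
cofree.

For general $J'$, filter $\W_{[\lam]}/\sum_{a\in J'_-}y_a\W_{[\lam]}$ by powers
of the remaining $y_a$, $a\in J_-$. The graded pieces are sums of copies of
$\overline{\W}$, so the higher Koszul cohomology for $J'_+$ vanishes. This
proves the claim for $\W$. Applying the exact functor $\Psi$ proves it for
$\I$.

(3) For $N=\C_\lam$ this is (2) and Lemma \ref{Lem:Clifford}. In general, for
each $d$ the block $N_{[\lam]}$ has a finite filtration whose factors are
shifts of $\C_\lam$ or have all weights greater than $d$. For large $d$ the
latter do not contribute to a given weight space of the complex.
\end{proof}

By Theorem \ref{Th:known} there is a unique natural isomorphism of modules
$\Psi\Phi(N)\cong N$ whose image under $\Phi$ is the isomorphism (4) for
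$M=\Phi(N)$. We must show that it respects products. This is not formal,
because we do not yet know that a product on $N$ comes from $\KL_\fa$.

By an {\em intertwiner} we mean a homogeneous map $Y:A\otimes B\to C((x))$ that
satisfies the Borcherds identity with the fields of $\fz_\fa$, or of $\affg$ in
the case of $\KL_\fa$. No translation axiom is imposed. We identify $Y$ with
$x^kY$, that is, we evaluate at $x=1$. Intertwiners form a module over
$\LZ^{\otimes3}$, and $\Phi$ and $\Psi$ act on them linearly. The isomorphism
(4) is compatible with intertwiners. Indeed, after freely adjoining a
translation operator to $A$, $B$ and $C$, an intertwiner becomes the product of
a nilpotent extension of the affine vertex algebra by $A\oplus B\oplus C$.

We need the completeness of the Bethe ansatz in the following form. The
intertwiners from $\Weyl_\lam\otimes\Weyl_{\lam'}$ to the dual Weyl module with
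top $V_{\lam''}$ form the space
$\Hom_\g(V_\lam\otimes V_{\lam'},V_{\lam''})$, on which $\LZ^{\otimes 3}$ acts
through the Gaudin algebra \cite{FFR}.

\begin{Th}[\cite{Ryb}]\label{Th:Rybnikov}
Every monodromy-free $\fa$-oper on $\mathbb{P}^1\setminus\{1,0,\infty\}$ with
regular singularities, and with the residues corresponding to
$\lam,\lam',\lam''$, is a joint eigenvalue on this space.
\end{Th}

\begin{Pro}\label{Pro:faithful}
If $Y$ is an intertwiner in $\mc{A}_\fa$ and $\Phi(Y)=0$, then $Y=0$.
\end{Pro}

\begin{proof}
Suppose $Y\neq0$. Passing to submodules of $A,B$ and a quotient of $C$, we may
assume that $A,B,C^\vee$ are cyclic and that $A,B,C$ lie in blocks
$\lam,\lam',\lam''$. Let $M$ be the dual Weyl module with top $V_{\lam''}$.
Every nonzero graded submodule of $M$ contains $\Irr_{\lam''}$, so
$\Psi(M)^\vee$ is cyclic. Two cyclic modules are both quotients of a cyclic
submodule of their direct sum. We may therefore enlarge $A,B,C$ so that there
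are surjections $A\to\fz_\lam$, $B\to\fz_{\lam'}$ and an injection
$\Psi(M)\to C$, up to shifts.

Now $A,B,C^\vee$ are quotient algebras of $\LZ$, and each $P_i$ defines Laurent
series at $1,0,\infty$ with coefficients in them. The space of intertwiners is
$\mc{O}^*$, where $\mc{O}$ is the quotient of the algebra
$A\otimes B\otimes C^\vee$ by the Borcherds relations. By the residue theorem
these relations say that the three series are expansions of one rational
function, regular elsewhere. So $\mc{O}$ is generated by finitely many partial
fraction coefficients.

A character $\chi$ of $\mc{O}$ is an oper on
$\mathbb{P}^1\setminus\{1,0,\infty\}$. The $y_{i,n}$ with $n\geq0$ are
nilpotent in $A$ and $B$. By Lemma \ref{Lem:free}(1), $\chi$ factors through
$\fz_\lam$ at $1$ and through $\fz_{\lam'}$ at $0$, so it is monodromy-free.
The $y_{i,n}$ with $n\leq0$ are nilpotent in $C^\vee$, so $\chi$ has a regular
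singularity at $\infty$ with the residue corresponding to $\lam''$. Thus
Theorem \ref{Th:Rybnikov} applies to every $\chi$. In particular there are
finitely many characters, and $\dim\mc{O}<\infty$.

The kernel of $\Phi$ is a nonzero submodule of $\mc{O}^*$. It contains an
eigenvector, and hence a character $\chi$. Compose the eigenvector given by
Theorem \ref{Th:Rybnikov} with the surjections $\Phi(A)\to\Weyl_\lam$,
$\Phi(B)\to\Weyl_{\lam'}$ and the injection $M\to\Phi(C)$. We obtain an
intertwiner $Y'\neq0$ with eigenvalue $\chi$. The $\chi$-eigenspace of
$\mc{O}^*$ is $\C\chi$, so $\Psi(Y')\in\C\chi$. Then $Y'=\Phi\Psi(Y')=0$, a
contradiction.
\end{proof}

\begin{Th}\label{Th:inverse}
For every algebra $A$ in $\mc{A}_\fa$ we have
\[
H^0(\LZ,\I\otimes A)=\Psi\Phi(A)\cong A
\]
as vertex algebras over $\fz_\fa$. Hence $\Phi(A)$ is the unique algebra in
$\KL_\fa$ whose reduction is $A$.
\end{Th}

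\begin{proof}
The equality holds because $\Psi$ is exact. The module isomorphism
$\Psi\Phi(A)\cong A$ transports a second product to $A$. By Theorem
\ref{Th:known}(4) for $M=\Phi(A)$, the two products have the same image under
$\Phi$. They agree by Proposition \ref{Pro:faithful}. Uniqueness follows from
Theorem \ref{Th:known}(4).
\end{proof}

\section{Semi-infinite cohomology and gluing along the center}
\label{sec:comparison}

\begin{Th}\label{Th:comparison}
Let $M$ be an algebra in $\KL_{\fa\oplus\fa}$, and let $N$ be its reduction for
both actions. There is a natural injective homomorphism of vertex algebras
$\Tr(M)\to H^\bullet(\LZ,N)$ preserving weights and degrees. Its image is
$H^\bullet(\LZ,N)^\eta$.
\end{Th}

\begin{proof}
For a complex $L$ of critical level $\affg\oplus\affg$-modules, let $T(L)$ be
the total relative semi-infinite cohomology of $L\otimes M$, where each action
on $L$ is glued to the corresponding action on $M$. The functor $T$ sends the
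quasi-isomorphisms below to isomorphisms. It also sends homomorphisms of
differential graded vertex algebras to homomorphisms of vertex algebras.

Let $\mc{K}=C(\W\otimes\W)$. Taking the two semi-infinite cohomologies one
after the other and using Theorem \ref{Th:known}(3), we find
\begin{align}\label{eq:T}
T(\D)\cong\Tr(M),\qquad T(\mc{K})\cong H^\bullet(\LZ,N).
\end{align}
In each case the first cohomology taken is concentrated in degree zero, so
these are isomorphisms of vertex algebras. The second one commutes with $\eta$.
By the tensor decomposition in Lemma \ref{Lem:Clifford}(1), which is
$\affg\oplus\affg$-equivariant, the map $T(\mc{K}^\eta)\to T(\mc{K})$ is
injective with image $H^\bullet(\LZ,N)^\eta$.

For a complex $L$, let $L_{\leq0}$ be the subcomplex spanned by the cochains of
negative degree and the cocycles of degree zero. By Lemma \ref{Lem:free}(3),
$\mc{K}^\eta$ has cohomology only in degree zero. So $H^{i}(\mc{K})=0$ for
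$i<0$, and $H^0(\mc{K}^\eta)=H^0(\mc{K})\cong\D$. We obtain a commutative
diagram
\[
\begin{array}{ccccc}
 & & (\mc{K}^\eta)_{\leq0} & \overset{\sim}{\longrightarrow} & \mc{K}^\eta\\
 & & \big\downarrow{\scriptstyle\wr} & & \big\downarrow\\
\D & \overset{\sim}{\longleftarrow} & \mc{K}_{\leq0} & \longrightarrow & \mc{K}
\end{array}
\]
in which the marked arrows are quasi-isomorphisms. The bottom row consists of
differential graded vertex algebras. Applying $T$ to it and using \eqref{eq:T}
gives the homomorphism. The top row identifies it with
$T(\mc{K}^\eta)\to T(\mc{K})$.
\end{proof}

\begin{Rem}
Let $M=\Weyl_0\otimes\Weyl_0$. Then $H^\bullet(\LZ,N)$ is the exterior algebra
over $\fz_\fa$ on the $\partial^nc^i$. Taking the kernel of $\eta$ removes the
generators with $n\leq2d_i$, and leaves generators of weights
$d_i+1,d_i+2,\dots$. This agrees with the computation of $\Tr(M)$ by Frenkel
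and Teleman \cite{FT}.
\end{Rem}

\section{Chiral universal centralizers with fermions}\label{sec:centralizer}

For an $\fa$-module $E$, the operator $\nu_E=\sum_a\nu_a(y)b_a$ acts on each
block of $\I_\fa\otimes\Lambda(E)$. Define
\begin{align}\label{eq:A}
\A(\fa,E)=\bigl(\I_\fa\otimes\Lambda(E)\bigr)^{\nu_E}\in\mc{A}_\fa .
\end{align}
This resembles the realization of symplectic fermions as the kernel of a zero
mode on a $bc$-system. We have $\A(\fa,0)=\I_\fa$ and
$\A(\fa_1\oplus\fa_2,E_1\oplus E_2)=\A(\fa_1,E_1)\otimes\A(\fa_2,E_2)$. Theorem
\ref{Th:known} gives $\ch\I_{[\lam]}=\zeta_\lam(\fa)^2$. So for admissible $E$,
Lemma \ref{Lem:Clifford}(2) yields
\begin{align}\label{eq:chA}
\sch\A(\fa,E)_{[\lam]}=\zeta_\lam(\fa)^2\,\zeta_\lam(E)^{-2}.
\end{align}
It also shows that the lowest weight space of this block is one-dimensional, of
weight the leading exponent of \eqref{eq:chA}.

We first describe how $\I$ behaves under restriction. Let $\fa\subset\fa'$, and
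write $\fa'=\fa\oplus\fm$ as $\fa$-modules. The generators of $\fz_{\fa'}$ split
accordingly into $P^\fa$ and $P^\fm$. Consider the differential graded vertex
algebra
\[
C_\fm=\I_{\fa'}\otimes\Lambda(\fm),\qquad Q=\sum_aP_a^\fm c^a .
\]
A block of $C_\fm$ is acyclic unless its character kills the $P^\fm_{i,0}$,
that is, unless the character is one of the $\chi_\lam$ of $\fa$.

\begin{Pro}\label{Pro:restriction}
\begin{enumerate}
\item We have $H^i(C_\fm)=0$ for $i<0$. If $\theta$ is an $\fm$-valued operator
on a block as in Lemma \ref{Lem:Clifford}, then $H(C_\fm)^\theta=H^0(C_\fm)$ on
that block.
\item $H^0(C_\fm)\cong\I_\fa$ as vertex algebras over $\fz_\fa$.
\end{enumerate}
\end{Pro}

\begin{proof}
(1) By \eqref{eq:functorial}, the $\fm$-component of $\mu_{\fa'}$ vanishes at
$y^\fm=0$. Writing it as $\sum\theta_ay^\fm_a$ gives one operator $\theta$ of
the required kind. The module $\fm$ is admissible, and we may choose
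$J_{\fa'}=J_\fa\sqcup J_\fm$. For any $\theta$, Lemma \ref{Lem:Clifford}
identifies $C_\fm^\theta$ with $K_{J_\fm}(\I_{\fa',[\lam]})$. This has
cohomology only in degree zero by Lemma \ref{Lem:free}(2), and both claims
follow from Lemma \ref{Lem:Clifford}(1).

(2) Series vanishing at $y^\fm=0$ act null-homotopically on $C_\fm$. So each
$H^j(C_\fm)$ lies in $\mc{A}_\fa$, by \eqref{eq:functorial}. Put
$B=H^0(C_\fm)$. Regard $\I_\fa$ as an algebra in $\mc{A}_{\fa'}$, and form the
gluing complex for $\fa'$:
\[
C(\I_{\fa'}\otimes\I_\fa)=C_\fm\otimes\I_\fa\otimes\Lambda(\fa).
\]
Its zeroth cohomology is $\I_\fa$, by Theorem \ref{Th:inverse} for $\fa'$.

On the other hand there is a multiplicative spectral sequence with
$E_2^{i,j}=H^i(\LZ,H^j(C_\fm)\otimes\I_\fa)$, where $\LZ$ now refers to $\fa$.
By (1) and Lemma \ref{Lem:free}(3) it lies in the first quadrant. So the zeroth
cohomology is also $H^0(\LZ,B\otimes\I_\fa)$. This is $B$, by Theorem
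\ref{Th:inverse} for $\fa$.
\end{proof}

\begin{Th}\label{Th:excess}
Let $(\varphi,\psi):\fa'\to\fk\oplus\fk$ be an injective homomorphism. Suppose
that $\fa=\ker(\varphi-\psi)$ is semisimple with principal triple $(e,h,f)$,
and let $F$ be the $\fa$-module $\coker(\varphi-\psi)$. Let $E$ be an
$\fa'$-module such that $\A(\fa',E)$ is a vertex subalgebra of
$\I_{\fa'}\otimes\Lambda(E)$. Then $\A(\fa,E\oplus F)$ is a vertex subalgebra
of $\I_\fa\otimes\Lambda(E\oplus F)$, and
\[
\Tr\bigl(\Phi_{\fk\oplus\fk}\A(\fa',E)\bigr)\cong
H^\bullet(\LZ,\A(\fa',E))^\eta\cong\A(\fa,E\oplus F)
\]
as vertex algebras, where $\LZ$ and $\eta$ refer to $\fk$. The second
isomorphism is $\fz_{\fa'}$-linear.
\end{Th}

\begin{proof}
The first isomorphism follows from Theorems \ref{Th:inverse} and
\ref{Th:comparison}. For the second, choose $\fa$-module decompositions
$\fa'=\fa\oplus\fm$ and $\fk=\fm\oplus F$, where $\fm$ is embedded in $\fk$ by
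$\varphi-\psi$. Since $\varphi$ and $\psi$ act linearly on opers,
\[
C':=C\bigl(\I_{\fa'}\otimes\Lambda(E)\bigr)
=C_\fm\otimes\Lambda(E)\otimes\Lambda(F)
\]
as differential graded vertex algebras, with zero differential on the last two
factors. The subcomplex $C(\A(\fa',E))$ is the kernel of $\nu_E$. By Lemma
\ref{Lem:Clifford}(1), the algebra we wish to compute is therefore the joint
kernel of $\nu_E$ and $\eta$ on
\[
H(C')=H(C_\fm)\otimes\Lambda(E\oplus F).
\]

Fix a block $\lam$ of $\fa$. Consider an operator $\sum g_ab_a$, where $a$ runs
over modes of $E\oplus F$. Its action on $H(C')$ depends only on the $g_a$ at
$y^\fm=0$, because
\[
\sum g_{a,s}\,y^\fm_s\,b_a=\Bigl[Q,\sum g_{a,s}\,b_sb_a\Bigr],
\]
where $s$ runs over the modes of $\fm$. In particular, $\nu_E$ acts as the
operator attached to the restriction of $E$ to $\fa$.

Write $\eta=\eta'+\eta''$, where $\eta'$ contains the modes of $\fm$ and
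$\eta''$ those of $F$. Both anticommute with $Q$. At $y^\fm=0$ the two
$\fk$-opers coincide, so there $\eta$ equals $\nu_\fk=\nu_\fm+\nu_F$, by
\eqref{eq:functorial} and \eqref{eq:eta}. Hence $\eta''$ acts on $H(C')$ as
$\nu_F$, which takes values in $F$. The $\fm$-component of $\eta$ thus acts as
the $\fm$-component of $\eta'$. The latter is an operator on $C_\fm$ with the
constant terms of $\nu_\fm$. By Proposition \ref{Pro:restriction}, its kernel
on $H(C')$ is
\[
H^0(C_\fm)\otimes\Lambda(E\oplus F)\cong\I_\fa\otimes\Lambda(E\oplus F).
\]
All components of $\eta'$ vanish on this space, since $H^{-1}(C_\fm)=0$. The
remaining conditions are $\nu_E=0$ and $\nu_F=0$, and these define
$\A(\fa,E\oplus F)$.
\end{proof}

Call an algebra in $\mc{A}_\fa$ {\em conformal} if it has a conformal vector
that induces the grading and acts on the image of $\fz_\fa$ by infinitesimal
changes of coordinate. For an algebra in $\KL_\fa$ we require that the currents
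be primary of weight one. Put $\kappa(E)=\sum_i(6d_i^2+6d_i+1)$. Then
$\Lambda(E)$ has central charge $-2\kappa(E)$, and
$\kappa(\fa)=\rk\fa+24(\rho|\rho^\vee)$. By \cite[\S\S6--7]{Ara}, $\W$ and $\I$
are conformal, of central charges $\dim\fa+\kappa(\fa)$ and $2\kappa(\fa)$.

The difference of two opers in canonical form is a tuple of
$(d_i+1)$-differentials \cite[\S4.2]{Fre}. So if $A$ is conformal, the fields
$P_i-P'_i$ of $\W\otimes A$ are primary, and the total conformal vector of
$C(\W\otimes A)$ is a cocycle. Hence $\Phi_\fa(A)$ is conformal, with
\begin{align}\label{eq:cPhi}
c(\Phi_\fa A)=c(A)+\dim\fa-\kappa(\fa).
\end{align}

\begin{Co}\label{Co:algebra}
Let $E$ be a direct sum of modules of the form $\fa$ or $\fb/\fa$, where
$\fa\subset\fb$. Then $\A(\fa,E)$ is a vertex subalgebra of
$\I_\fa\otimes\Lambda(E)$. It is conformal of central charge
$2\kappa(\fa)-2\kappa(E)$.
\end{Co}

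\begin{proof}
We add the summands one at a time by Theorem \ref{Th:excess}. To add $\fa$,
take $\fa'=\fk=\fa$ and $\varphi=\psi=\mathrm{id}$. To add $\fb/\fa$, take
$\fa'=\fa\oplus\fa$, $\fk=\fb$, the two projections, and the algebra
$\A(\fa,E)\otimes\I_\fa$. The operation $\Tr$ lowers the central charge by
$2\dim\fk$. So by \eqref{eq:cPhi}, $\Tr\circ\,\Phi_{\fk\oplus\fk}$ lowers it by
$2\kappa(\fk)$. Finally $\kappa(\fa')-\kappa(\fk)=\kappa(\fa)-\kappa(F)$.
\end{proof}

\section{Twisted chiral algebras of class $\mc{S}$}\label{sec:classS}

We return to the notation of the introduction. The group $\Gamma$ fixes a
principal triple of $\cg$, and this triple is principal in $\cg^H$ for every
subgroup $H$. A twisted surface $\Sigma$ carries a local system $\mc{L}$ of Lie
algebras with fiber $\cg$. Let $\fa_\Sigma$ be its algebra of global sections,
and $\fk_j\cong\cg^{\sigma_j}$ its algebra of sections near the $j$-th
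puncture. Restriction gives a homomorphism
\[
\fa_\Sigma\to\fk_\Sigma:=\bigoplus_j\fk_j,
\]
which is injective if every component has a puncture.

Suppose that $\Sigma$ is connected, so that $\fa=\fa_\Sigma\cong\cg^H$. If $H$
has order two, then $\cg/\fa$ is irreducible. If $H$ has order three or six,
then $\fa$ has type $G_2$, and $\cg/\fa$ is the sum of two copies of the
seven-dimensional module $B_3/G_2$. So all irreducible summands of $\cg$ are
orthogonal, admissible, and of the form allowed in Corollary \ref{Co:algebra}.

Let $H^1_\Sigma$ be the first cohomology of the compact surface with
coefficients in the direct image of $\mc{L}$. It is an $\fa$-module built from
these summands. It is symplectic by Poincar\'e duality, so each multiplicity is
even. Thus $H^1_\Sigma\cong E_\Sigma\oplus E_\Sigma$ for an $\fa$-module
$E_\Sigma$, unique up to isomorphism. The Euler characteristic gives
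\begin{align}\label{eq:Euler}
2[\fa_\Sigma]-2[E_\Sigma]=\sum_j[\fk_j]-(2g-2+b)[\cg]
\end{align}
in the representation ring of $\fa_\Sigma$.

\begin{Def}
For a connected twisted surface we set
\[
\V_\Sigma=\Phi_{\fk_\Sigma}\bigl(\A(\fa_\Sigma,E_\Sigma)\bigr),
\]
omitting $\Phi$ if there are no punctures. For a disjoint union we take the
tensor product, and let $E_\Sigma$ be the direct sum. The cohomological degree
on $\V_\Sigma$ is that of $\Lambda(E_\Sigma)$.
\end{Def}

No pants decomposition enters this definition. If every component has a
puncture, Theorem \ref{Th:inverse} says that $\V_\Sigma$ is the unique algebra
in $\KL_{\fk_\Sigma}$ whose reduction at all the punctures is
$\A(\fa_\Sigma,E_\Sigma)$. For a sphere we use the list of monodromies as a
subscript.

\begin{Pro}\label{Pro:initial}
\begin{enumerate}
\item The reduction of $\V_\Sigma$ at an untwisted puncture is the algebra of
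the surface with that puncture filled in.
\item $\V_{(\sigma,\sigma^{-1})}$ is the algebra $\D$ of $G_\sigma$, and
$\V_{(1,\sigma,\sigma^{-1})}\cong\Phi_{\cg}(\V_{(\sigma,\sigma^{-1})})$.
\item The algebras $\V_{(1,\dots,1)}$ are those of \cite{Ara}, up to twisting
some of the actions by $\tau$.
\end{enumerate}
\end{Pro}

\begin{proof}
Filling in an untwisted puncture changes neither $\fa_\Sigma$ nor $E_\Sigma$,
so (1) follows from uniqueness. In (2) and (3) we have $E_\Sigma=0$ by
\eqref{eq:Euler}. The algebra $\D$ reduces to $\I$, and so do the algebras of
\cite{Ara}, by \cite[\S10]{Ara}. So uniqueness applies again. The last claim of
(2) follows from (1) and Theorem \ref{Th:known}(4).
\end{proof}

The second formula in (2) is the mixed gluing by which the trinion is defined
in \cite{BN}.

To {\em glue} two punctures, we identify small circles around them by an
orientation reversing map, and choose an isomorphism of the $\Gamma$-bundles
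over this map. This identifies the two algebras $\fk_j$, and hence their
Langlands duals. Several pairs may be glued at once; $\Tr$ then refers to the
direct sum of the Lie algebras involved.

\begin{Th}\label{Th:main}
Let $\Sigma'$ be a connected twisted surface obtained from $\Sigma$ by gluing
one or more pairs of punctures. Then
\[
\Tr(\V_\Sigma)\cong\V_{\Sigma'}
\]
as vertex algebras. The isomorphism preserves weights, total degrees, and the
affine actions at the remaining punctures.
\end{Th}

\begin{proof}
Let $\fk$ be the algebra of sections of $\mc{L}$ over the gluing circles.
Restriction from their two sides gives
$(\varphi,\psi):\fa_\Sigma\to\fk\oplus\fk$. This is injective, since each
component of $\Sigma$ meets a gluing circle. A section descends to $\Sigma'$ if
and only if its two restrictions agree, so
$\ker(\varphi-\psi)=\fa_{\Sigma'}$. Put $F=\coker(\varphi-\psi)$.

Gluing does not change the Euler characteristic of the punctured surface. Hence
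\eqref{eq:Euler} gives
\[
[\fa_{\Sigma'}]-[E_{\Sigma'}]=[\fa_\Sigma]-[E_\Sigma]-[\fk].
\]
We also have $[\fa_{\Sigma'}]-[F]=[\fa_\Sigma]-[\fk]$. Therefore
$E_{\Sigma'}\cong E_\Sigma\oplus F$ as $\fa_{\Sigma'}$-modules.

Let $\Psi'$ be the reduction at the punctures that are not glued. Then
$M=\Psi'(\V_\Sigma)$ is an algebra in $\KL_{\fk\oplus\fk}$ with reduction
$\A(\fa_\Sigma,E_\Sigma)$. Being exact, $\Psi'$ commutes with $\Tr$. By
Theorems \ref{Th:comparison} and \ref{Th:excess},
\[
\Psi'\bigl(\Tr(\V_\Sigma)\bigr)\cong\Tr(M)\cong
H^\bullet(\LZ,\A(\fa_\Sigma,E_\Sigma))^\eta\cong\A(\fa_{\Sigma'},E_{\Sigma'})
\]
as vertex algebras over $\fz_{\fk_{\Sigma'}}$. This is the assertion if
$\Sigma'$ has no punctures. Otherwise $\Tr(\V_\Sigma)$ lies in
$\KL_{\fk_{\Sigma'}}$ by the character formula of Theorem \ref{Th:known}(2),
and we conclude by applying $\Phi_{\fk_{\Sigma'}}$.
\end{proof}

\begin{Co}[S-duality]
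For every pants decomposition of a connected twisted surface $\Sigma$, gluing
the trinion algebras gives $\V_\Sigma$. The circles may be glued all at once,
or one at a time in any order. In particular \eqref{eq:ab} holds.
\end{Co}

\begin{Rem}
The reduction for an arbitrary nilpotent element is exact on the
Kazhdan-Lusztig category (see \cite[Theorem 6.1]{Ara}), so it commutes with
$\Tr$. The corollary therefore extends to surfaces whose punctures are labeled
by nilpotent orbits of the $\g_{\sigma_j}$.
\end{Rem}

\begin{Pro}\label{Pro:character}
Let $\Sigma$ be connected, with $b\geq1$ and $2g-2+b>0$. Then $\V_\Sigma$ is
conical, with supercharacter \eqref{eq:index}. It has a unique conformal vector
that induces the grading and makes the currents primary. The central charge is
\eqref{eq:cc}. If $E_\Sigma=0$, then $\V_\Sigma$ is simple.
\end{Pro}

\begin{proof}
The dominant coweights of $\cg^H$ are the elements of $P_+^H$. By
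\eqref{eq:chA}, Theorem \ref{Th:known}(2) and \eqref{eq:Euler}, the block
$\lam$ has supercharacter
\[
\frac{\zeta_\lam(\fa_\Sigma)^2}{\zeta_\lam(E_\Sigma)^2}
\prod_j\frac{\ch\Weyl^{(j)}_\lam}{\zeta_\lam(\fk_j)}
=\zeta_\lam(\cg)^{-(2g-2+b)}\prod_j\ch\Weyl^{(j)}_\lam .
\]
This proves \eqref{eq:index}. The lowest weight space of the block is
$\bigotimes_jV_\lam^{(j)}$, in weight $(2g-2+b)\langle\lam,\rho^\vee\rangle$.
So all weights are nonnegative, and the weight zero space is $\C$.

By Corollary \ref{Co:algebra} and \eqref{eq:cPhi}, $\V_\Sigma$ is conformal of
central charge
$2\kappa(\fa_\Sigma)-2\kappa(E_\Sigma)+\sum_j(\dim\fk_j-\kappa(\fk_j))$. By
\eqref{eq:Euler} this is \eqref{eq:cc}.

Let $\omega$ and $\omega+u$ be two such conformal vectors. Then $u_{(1)}=0$,
and skew-symmetry applied to $u_{(1)}\omega$ gives $2u=\partial L_1u$. The
vector $L_1u$ has weight one and is invariant under all $\g_{\sigma_j}$. The
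weight one space of the block $0$ is $\bigoplus_j\g_{\sigma_j}$, and any other
block can meet weight one only in its lowest weight space. Neither contains a
nonzero invariant, so $u=0$.

Finally, if $E_\Sigma=0$, the equivalence $\Psi$ takes a nonzero proper ideal
of $\V_\Sigma$ to one of the simple algebra $\I_{\fa_\Sigma}$.
\end{proof}

By the uniqueness statement, the isomorphism of Theorem \ref{Th:main} preserves
conformal vectors whenever $\Sigma'$ is as in Proposition \ref{Pro:character}.

\appendix
\section{Examples}\label{sec:examples}

Let $\Sigma$ be the once-punctured torus with holonomies $1$ and $\sigma$. Then
$\fa_\Sigma=E_\Sigma=\cg^\sigma$, so both sides of \eqref{eq:ab} are isomorphic
to
\[
\Phi_{\cg}\bigl(\A(\cg^\sigma,\cg^\sigma)\bigr).
\]
In the first decomposition the fermions come from the cokernel of $1-\sigma$ on
$\cg$. In the second they come from the cokernel of the zero map on
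$\cg^\sigma$.

Now let $\g$ be of type $D_4$, so that $\kappa(\cg)=340$. Let $\gamma\in\Gamma$
have order three, and let $s,s'$ be transpositions with $ss'\gamma=1$. There
are two kinds of trinions with three twisted punctures:
\[
\begin{array}{c|c|c|c|c}
\text{monodromies} & \text{affine symmetry} & \fa_\Sigma & E_\Sigma & c\\ \hline
(s,s',\gamma) & C_3\oplus C_3\oplus G_2 & G_2 & 0 & -284\\
(\gamma,\gamma,\gamma) & G_2\oplus G_2\oplus G_2 & G_2 & B_3/G_2 & -298
\end{array}
\]
The first is simple and purely even. The second has odd fields, which come from
a single $bc$-system of weights $(4,-3)$. Gluing $\V_{(\gamma,\gamma,\gamma)}$
to $\V_{(\gamma^{-1},\gamma^{-1},\gamma^{-1})}$ gives the sphere with
monodromies $(\gamma,\gamma,\gamma^{-1},\gamma^{-1})$, which can also be cut
along an untwisted circle. Hence
\[
\V_{(\gamma,\gamma,\gamma)}\circ\V_{(\gamma^{-1},\gamma^{-1},\gamma^{-1})}
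\cong\V_{(\gamma,\gamma^{-1},1)}\circ\V_{(1,\gamma,\gamma^{-1})},
\]
where the left side is a $G_2$-cohomology and the right side is a
$D_4$-cohomology.

\end{document}
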